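\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vor}{Vor}

\title{Long-range order in dense packings of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the distances over which a packing of equal balls in $\R^3$ must be
crystalline if its density falls short of the Kepler bound by a small fraction
$\delta$. In most balls of radius $c\delta^{-1/2}$ the packing nearly coincides
with a single Barlow packing. In most balls of radius $c\delta^{-1}$ its
tetrahedra and octahedra have essentially two orientations, those of a twinned
face-centered cubic crystal. Both orders of magnitude are best possible.

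It follows that an optimal packing of $N$ balls in a convex container is a
polycrystal whose grains contain a number of balls proportional to $N$.
\end{abstract}

\maketitle

\section{Introduction}

Hales and Ferguson proved that no packing of equal balls in $\R^3$ has density
greater than $\pi/\sqrt{18}$, see \cite{hal05,lag02}. This value is attained by
the Barlow packings, i.e., the stackings of close-packed triangular layers. The
best packing in a large container, and the best code on $S^3$ with a small angle,
can miss it by a small fraction $\delta$. Such packings are expected to be
polycrystals with grains that grow as $\delta\to0$. The proof of the Kepler
conjecture gives no size for the grains. It shows, by compactness, that a
neighborhood of fixed radius around a typical ball resembles a Barlow packing.

Quantitative stability theorems are known for sphere packings in dimensions 8 and
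24, see B\"or\"oczky, Radchenko and Ramos \cite{brr24}, and for some optimal
spherical codes \cite{bg17}. Polycrystalline structure has been established for
sticky discs in the plane \cite{dnp19,fks21}. In space, Flatley and Theil
\cite{ft15} proved crystallization for potentials with a three-body term that
favors the face-centered cubic lattice. Hard balls have no such preference.
Their local orientation can jump across a twin plane with no loss of density, and
these jumps generate a dense group of rotations. So the loss of density does not
control the variation of the orientation, even modulo a finite group.

In this paper we find the exact order of the size of the grains. There are two
answers: $\delta^{-1/2}$ for the positions of the balls and $\delta^{-1}$ for the
orientation. We know of no earlier bound in terms of $\delta$ for either of them.
The constant factors come from compactness arguments and are not explicit.

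In Section \ref{sect:main} we state the main theorem. We also recall the local
inequality of Hales and Ferguson and derive from it a linear bound on the defects
and the strain of a dense packing.

Section \ref{sect:fields} constructs conservation laws that remain valid across
all twin planes. They play the part of the entropies in compensated compactness,
as used for instance in \cite{dkmo01}. Their existence rests on a spectral gap in
the rotation group. Section \ref{sect:orient} uses these laws to show that an
orientation present on a fixed fraction of a ball spreads, up to twinning, to
nearly all of it. This statement can be iterated over scales with no loss, which
gives the scale $\delta^{-1}$.

The scale $\delta^{-1/2}$ is obtained in Section \ref{sect:pos} by developing the
packing along planes that avoid the defects. In Section \ref{sect:ex} we give
examples showing that neither scale can be increased. We close with applications
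to finite packings and to spherical codes.

\section{Notation and preliminaries}\label{sect:not}

A \emph{packing} is a set $X\subset\R^3$ with all distances at least $\sqrt2$. In
this normalization the face-centered cubic (fcc) lattice is
$D_3=\{x\in\Z^3:x_1+x_2+x_3\text{ even}\}$, with volume $2$ per point. We write
$|\cdot|$ for volume and for cardinality, $B(y,r)$ for an open ball, and
$\lambda B$ for the concentric ball that is $\lambda$ times larger. A packing has
\emph{deficit at most} $\delta$ if
$$
 \liminf_{R\to\infty}\frac{|X\cap B(0,R)|}{|B(0,R)|}\ge\frac{1-\delta}2 .
$$
Unless a dependence is indicated, $c$ and $C$ denote positive absolute constants.

\subsection{Frames}
A \emph{frame} is a lattice $F=g\Z^3$ with $g\in SO(3)$. The distance $d(F,F')$
is the least value of $\|\rho-I\|$ over the rotations with $\rho F=F'$. Let
$$
 N_1=(1,1,1),\quad N_2=(1,-1,-1),\quad N_3=(-1,1,-1),\quad N_4=(-1,-1,1),
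$$
and $n_i=N_i/\sqrt3$. Then $\sum n_i=0$ and $n_i\cdot n_j=-1/3$ for $i\ne j$. Let
$r_i$ be the half-turn about $n_i$. The vectors $\pm gn_i$ are the
\emph{diagonals} of $F$. The \emph{twin} of $F$ along $gn_i$ is the frame
$gr_i\Z^3$, which is the mirror image of $F$ in the plane $(gn_i)^\perp$.

If consecutive indices are distinct and $k\ge1$, then
$$
 3^kr_{i_1}\cdots r_{i_k}\equiv\pm N_{i_1}N_{i_k}^T\not\equiv0\pmod 3 ,
$$
so $r_{i_1}\cdots r_{i_k}$ is not an integer matrix. Hence the $r_i$ generate a
free product of four groups of order two, a fact that goes back to
\cite{swi59,mas72}. Moreover, the frames obtained from $\Z^3$ by repeated
twinning form a $4$-regular tree $\cT$, in which every edge is labeled by a
diagonal. The \emph{depth} of a vertex is its distance from $\Z^3$ in $\cT$. The
\emph{branches} at a vertex are the four components left after its removal.

\subsection{Barlow packings}
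A Barlow packing $P$ is a union of parallel triangular layers with edge $\sqrt2$,
at distance $2/\sqrt3$, each placed over holes of the previous one. It lies in a
coset of a hexagonal lattice with minimum distance $\sqrt{2/3}$. Its Delaunay
\emph{tiles} are regular tetrahedra of volume $1/3$ and regular octahedra of
volume $4/3$. Eight tetrahedra and six octahedra meet at every point of $P$, and
they cover the ball of radius $2/\sqrt3$ about this point.

The slab between two consecutive layers belongs to a unique fcc packing $gD_3+a$.
Its frame $g\Z^3$ can be read off from any one of its tiles, and we put
$f_P=g\Z^3$ on the slab. The fcc packings of two adjacent slabs are either equal
or mirror images in the common layer. In the second case the plane of this layer
is a \emph{twin plane}. All twin planes of $P$ are parallel, and $f_P$ takes at
most two values, which are twins.

\subsection{Nearly regular packings}
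A \emph{cell} of a packing $X$ is the convex hull of four or six points of $X$
that lie within $1/100$ of the vertices of a regular tetrahedron or octahedron
with edge $\sqrt2$. Its frame is that of a closest such solid. Let $f(y)$ be the
frame of a cell containing $y$, say the first one in a fixed enumeration. If there
is no such cell, $f(y)$ is undefined, and we put $d(f(y),F)=1$ for all $F$.

Two sets are \emph{$t$-close} on a ball if every point of either set that lies in
the ball is within distance $t$ of the other set. The \emph{disorder} $e(y)$ is
the least $t$ such that $X$ is $t$-close on $B(y,20)$ to some Barlow packing,
or $1$ if this is smaller.

Fix a small absolute constant $t_0$. Where $X$ is $t$-close to $P$ with
$t\le t_0$, the cells of $X$ correspond bijectively to the tiles of $P$, because
$P$ has no distances between $\sqrt2$ and $2$. We use two consequences.

\begin{itemize}
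\item[(A)] For every $y$ there is a Barlow packing $P$ with
$\int_{B(y,5)}d(f,f_P)\le Ce(y)$. Indeed, if $t=e(y)\le t_0$, then
$d(f,f_P)\le Ct$ outside the $Ct$-neighborhood of the faces of the tiles.

\item[(B)] Let $X$ be $t$-close to $P$ on $B(y,R+5)$, where $t\le t_0$ and
$5\le R\le20$. Suppose that the edges of the cells in this ball have length at
most $\sqrt2+s$. Then $X$ is $Cs$-close on $B(y,R)$ to $hP$, where $h$ is an
isometry that moves the points of $B(y,R)$ by at most $Ct$. Indeed, the
tetrahedron and the octahedron are infinitesimally rigid, and the tiles that
meet a ball are connected through their faces.
\end{itemize}

\section{Dense packings and their disorder}\label{sect:main}

Let $B$ be a ball of radius $r$. We say that $B$ is \emph{$\eps$-oriented} if
there are twin frames $F,F'$ such that $f$ is within $\eps$ of $F$ or of $F'$ on
a subset of $B$ of volume at least $(1-\eps)|B|$. We say that $B$ is
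\emph{$\eps$-stacked} if there is a Barlow packing $P$ such that, with at most
$\eps r^3$ exceptions, the points of $X\cap B$ are within $\eps$ of $P$ and the
points of $P\cap B$ are within $\eps$ of $X$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $c(\eps)>0$ such that {\rm(a)} and {\rm(b)} hold for
every $\delta>0$ and every packing with deficit at most $\delta$.

{\rm(a)} If $1\le r\le c(\eps)\delta^{-1}$, then the centers of the balls of
radius $r$ that are not $\eps$-oriented form a set of upper density at most
$\eps$.

{\rm(b)} If $1\le r\le c(\eps)\delta^{-1/2}$, then the centers of the balls of
radius $r$ that are not $\eps$-stacked form a set of upper density at most
$\eps$.

{\rm(c)} Conversely, there are $\eps_0,C>0$ with the following property. For
every small $\delta$ there is a packing with deficit at most $\delta$ in which no
ball of radius at least $C\delta^{-1}$ is $\eps_0$-oriented, and there is another
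in which no ball of radius at least $C\delta^{-1/2}$ is $\eps_0$-stacked.
\end{theorem}

\subsection{The local inequality}
We use the theorem of Hales and Ferguson in the following form. A packing is
saturated if no point can be added to it, and $\Vor(v)$ denotes a Voronoi cell.

\begin{theorem}\label{thm:hf} {\rm(Hales and Ferguson \cite[Section 1]{hal05})}
For every saturated packing $Y$ there are numbers $a(v,w)=-a(w,v)$, $v,w\in Y$,
with $|a(v,w)|\le C$ and with $a(v,w)=0$ for $|v-w|>C$, such that
$$
 q(v):=|\Vor(v)|-2+\sum_w a(v,w)\ge0\qquad(v\in Y).
$$
For every $t>0$ there is $c(t)>0$, independent of $Y$, with the following
property. If $q(v)<c(t)$, then twelve points of $Y$ are within $t$ of the points
of a kissing arrangement about $v$ of the fcc or of the hexagonal close packing.
\end{theorem}

\emph{Remark.} In \cite{hal05} the correction to the volume is a sum of terms
$A(\Delta,v)$ over certain tetrahedra $\Delta$ with vertex $v$, and the four
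terms of each tetrahedron add up to zero. To get the form above, let $a(v,w)$ be
the sum of $(A(\Delta,v)-A(\Delta,w))/4$ over the tetrahedra with edge $vw$. The
last assertion is the case of equality, combined with the continuity of the score
on the compact space of decomposition stars.

\subsection{A linear bound on the disorder}
For a convex body $K$ let $b(K)$ be the volume of the unit neighborhood of its
boundary.

\begin{theorem}\label{thm:dis}
There are absolute constants $C,C_0$ such that for every packing $X$ and every
convex body $K$
$$
 \int_Ke\le C\big(|K|-2|X\cap K|+C_0\,b(K)\big).
$$
\end{theorem}

\begin{proof}
Denote the expression in parentheses by $D$. Extend $X$ to a saturated packing
$Y$ and sum $q(v)$ over $Y\cap K$. The terms $a(v,w)$ cancel away from the
boundary. So for $C_0$ large enough
\begin{equation}\label{eq:sum}
 \sum_{v\in Y\cap K}q(v)+2\,|(Y\setminus X)\cap K|+b(K)\le D .
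\end{equation}

A packing in which every point has one of the two kissing arrangements of Theorem
\ref{thm:hf} is a Barlow packing \cite[Section 1.3]{hal12}. By compactness there
are $c_1>0$ and $R_1>40$ such that $Y$ is $t_0$-close to a Barlow packing on
$B(v,30)$ whenever $v\in Y$ and $q<c_1$ on $Y\cap B(v,R_1)$. Call $v$
\emph{regular} if this condition holds and $Y\cap B(v,R_1)\subset X\cap K$. By
(\ref{eq:sum}), at most $CD$ points of $Y\cap K$ are not regular.

Let $M$ be the number of regular points. The cells with a regular vertex lie in
$K$ and have disjoint interiors. There are at least $2M$ tetrahedra and $M$
octahedra among them. The volume of a cell $\Delta$ is a smooth function of its
edge lengths. At the regular solid its partial derivatives are equal by symmetry
and positive by scaling. No edge is shorter than $\sqrt2$. Hence $|\Delta|$
exceeds the volume of the regular solid by at least $c\,s(\Delta)$, where
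$s(\Delta)$ is the total excess of its edges over $\sqrt2$. Therefore
$$
 c\sum_\Delta s(\Delta)\le|K|-2M\le CD .
$$
If all points of $Y$ within distance $30$ of $y$ are regular, then by (B) the
disorder $e(y)$ is at most $C\sum s(\Delta)$, summed over the cells in $B(y,25)$.
The remaining points $y\in K$ have volume at most $CD$, and $e\le1$ on them.
\end{proof}

Parts (a) and (b) of Theorem \ref{thm:main} reduce to the next two statements,
which hold for every packing. They are proved in Sections \ref{sect:orient} and
\ref{sect:pos}.

\begin{theorem}\label{thm:orient}
For every $\eps>0$ there is $\eta>0$ such that every ball $B$ of radius $r\ge1$
with $\int_{6B}e\le\eta r^2$ is $\eps$-oriented.
\end{theorem}

\begin{theorem}\label{thm:pos}
Let $\lambda=10^7$. For every $\eps>0$ there is $\eta>0$ such that every ball $B$
of radius $r\ge1$ with $\int_{\lambda B}e\le\eta r$ is $\eps$-stacked.
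\end{theorem}

Indeed, if the deficit is at most $\delta$, then by Theorem \ref{thm:dis} the
upper mean value of $e$ is at most $C\delta$. So the upper mean value of
$z\mapsto\int_{B(z,\lambda r)}e$ is at most $C\delta r^3$. By Markov's inequality
the hypotheses of the two theorems fail on sets of centers of upper density at
most $C\delta r/\eta$ and $C\delta r^2/\eta$, respectively. Part (c) is proved in
Section \ref{sect:ex}.

\section{Balanced fields}\label{sect:fields}

A \emph{field} is a map $T$ from the space of frames to $\R^3$. Its
\emph{imbalance} is
$$
 \sup|(T(F)-T(F'))\cdot n| ,
$$
taken over all frames $F$ and all diagonals $n$ of $F$, where $F'$ is the twin of
$F$ along $n$. The field is \emph{balanced} if the imbalance is zero. We put
$T(f(y))=0$ where $f$ is undefined. A balanced field gives an approximate
conservation law.

\begin{lemma}\label{lem:cons}
Let $T$ be a smooth balanced field and let $B$ be a ball of radius at least $1$.
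There is a vector function $Z$ on $2B$ with $|Z|\le\sup|T|$ and
$$
 \int_{2B}\big(|Z-T(f)|+|\dv Z|\big)\le C(T)\int_{6B}e .
$$
\end{lemma}

\begin{proof}
For a Barlow packing $P$ the function $T(f_P)$ is constant on each slab, and its
normal component does not jump. So its distributional divergence is zero. Take a
partition of unity by translates $\zeta_z$, $z\in\Z^3$, of one smooth nonnegative
function supported in $B(0,1)$. In the unit cube centered at $z$ choose a point
at which $e$ is at most its mean over the cube. Let $P_z$ be the Barlow packing
given by (A) for this point, and put $Z=\sum\zeta_zT(f_{P_z})$. Then
$$
 Z-T(f)=\sum_z\zeta_z\,\big(T(f_{P_z})-T(f)\big),\qquad
 \dv Z=\sum_z\nabla\zeta_z\cdot\big(T(f_{P_z})-T(f)\big),
$$
and both sums are estimated by (A).
\end{proof}

The main result of this section is that balanced fields are plentiful.

\begin{theorem}\label{thm:bal}
If $T_0$ is a continuous field with imbalance at most $s$, where $s>0$, then there
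is a smooth balanced field $T$ with $\sup|T-T_0|\le Cs$.
\end{theorem}

We need the following theorem of Bourgain and Gamburd \cite{bg08}. If two or more
elements of $SU(2)$ with algebraic entries generate a free group freely, then the
average of the translations by these elements and their inverses has norm less
than $1$ on the functions in $L^2(SU(2))$ with mean zero. A spectral gap is used
to construct measurable matchings in a similar spirit in \cite{gmp22}.

\begin{lemma}\label{lem:gap}
Every $h\in L^\infty(SO(3))$ can be written as $h=\psi_1+\dots+\psi_4$ with
$\psi_i(gr_i)=\psi_i(g)$ and $\|\psi_i\|_\infty\le C\|h\|_\infty$.
\end{lemma}

\begin{proof}
Write $p^\gamma(g)=p(g\gamma)$, and normalize the Haar measure to have total mass
$1$. The rotations $\gamma_1=r_1r_2$ and $\gamma_2=r_1r_3$ generate a free group
freely and have rational entries. Apply the theorem just quoted to their lifts to
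$SU(2)$. For indicator functions it gives
$\sum_k\|1_A-1_A^{\gamma_k}\|_1\ge c|A|(1-|A|)$. Integration over level sets
yields
$$
 \|p-\bar p\|_1\le C\sum_k\|p-p^{\gamma_k}\|_1\qquad(p\in L^1),
$$
where $\bar p$ is the mean of $p$. Both $\|p-p^{\gamma_k}\|_1$ and $2|\bar p|$
are at most $\sum_i\|p+p^{r_i}\|_1$. Hence
$$
 \|p\|_1\le C\sum_{i=1}^4\|p+p^{r_i}\|_1 .
$$
So $(p+p^{r_i})_{i=1}^4\mapsto\int ph$ is a well-defined functional of norm at
most $C\|h\|_\infty$ on a subspace of $(L^1)^4$. By the Hahn--Banach theorem it
is represented by functions $w_i$ with $\|w_i\|_\infty\le C\|h\|_\infty$. Take
$\psi_i=w_i+w_i^{r_i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bal}]
Regard a field as a function of $g\in SO(3)$ that is invariant on the right under
the rotation group of the cube. It is balanced if and only if each function
$T(g)\cdot gn_i$ is invariant under $g\mapsto gr_i$. The functions
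$$
 \phi_i(g)=\tfrac12\big(T_0(g)+T_0(gr_i)\big)\cdot gn_i
$$
have this invariance and differ from $T_0(g)\cdot gn_i$ by at most $s/2$. Since
$\sum n_i=0$, their sum $h$ is bounded by $2s$. Take the functions $\psi_i$ of
Lemma \ref{lem:gap} and put
$$
 T_1(g)=\frac34\sum_{i=1}^4\big(\phi_i(g)-\psi_i(g)\big)\,gn_i .
$$
The coefficients add up to zero, so $T_1(g)\cdot gn_i=\phi_i(g)-\psi_i(g)$. Thus
$T_1$ satisfies the balance equations and $|T_1-T_0|\le Cs$ almost everywhere.

The rotations of the cube permute the $r_i$ by conjugation and permute the lines
$\R n_i$ accordingly. So averaging $T_1$ over them on the right keeps both
properties and produces a measurable field $T_2$. Finally let
$T(g)=\int\xi(\rho)\,\rho\,T_2(\rho^{-1}g)\,d\rho$, where $\xi$ is a smooth
probability density on $SO(3)$. This field is smooth and balanced. Since $T_0$ is
continuous, $T$ is within $Cs$ of $T_0$ once $\xi$ is supported close enough to
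the identity.
\end{proof}

\section{Order of orientations}\label{sect:orient}

In this section we prove Theorem \ref{thm:orient}. Let $B$ be the unit ball and
$n$ a unit vector. Call a function $u:2B\to[0,1]$ \emph{$(\sigma,n)$-layered} if
for both vectors $\tau$ of some orthonormal basis of $n^\perp$ there is a vector
function $Z$ with
$$
 |Z|\le2,\qquad\int_{2B}\big(|Z-u\tau|+|\dv Z|\big)\le\sigma .
$$
For $\sigma=0$ this means that $u$ depends only on $n\cdot y$. For unit vectors
with $|n\cdot n'|=1/3$, let $n''$ be a unit vector orthogonal to both, and let
$$
 Q(n,n')=\{y:\ |n\cdot y|<1,\ |n'\cdot y|<1,\ |n''\cdot y|<1\}.
$$
Then $B\subset Q(n,n')\subset2B$. Angle brackets denote the mean over this
parallelepiped.

\begin{lemma}\label{lem:dc}
For every $\kappa>0$ there is $\sigma>0$ with the following property. If
$|n\cdot n'|=1/3$, $u$ is $(\sigma,n)$-layered and $u'$ is $(\sigma,n')$-layered,
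then $|\langle uu'\rangle-\langle u\rangle\langle u'\rangle|\le\kappa$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\sigma\to0$. We may assume
that $n,n'$ are fixed, that the bases converge, and that $u,u'$ converge weakly
to $\bar u,\bar u'$. The sequence $\dv Z$ tends to zero in $L^1$ and is bounded
in $W^{-1,\infty}$. By Murat's lemma \cite[Chapter 1]{eva90} it tends to zero in
$H^{-1}_{\rm loc}$. Also $Z-u\tau\to0$ in $L^2$. So the derivatives of $u$ along
$n^\perp$ and of $u'$ along $n'^\perp$ tend to zero in $H^{-1}_{\rm loc}$.

Choose $\tau'\perp n'$ with $\tau'\cdot n\ne0$. The curl of $un$ and the
divergence of $u'\tau'$ tend to zero in $H^{-1}_{\rm loc}$. The div--curl lemma
of Murat and Tartar \cite[Chapter 5]{eva90} now shows that $uu'$ converges weakly
to $\bar u\bar u'$. But $\bar u$ depends only on $n\cdot y$ and $\bar u'$ only on
$n'\cdot y$. Hence
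$\langle\bar u\bar u'\rangle=\langle\bar u\rangle\langle\bar u'\rangle$, a
contradiction.
\end{proof}

For a ball $B$ of radius $r$ put $m(B)=r^{-2}\int_{6B}e$. The point of the next
lemma is that the same precision $\beta$ occurs in the hypothesis and in the
conclusion.

\begin{lemma}\label{lem:spread}
For all $\eps,c_0\in(0,1)$ there are $\beta\in(0,\eps)$ and $\eta>0$ with the
following property. Let $B$ be a ball of radius at least $1$ with $m(B)\le\eta$.
Suppose that $f$ is within $\beta$ of one frame on a subset of $B$ of volume at
least $c_0|B|$. Then there are twin frames such that $f$ is within $\beta$ of one
of them on a subset of $B$ of volume at least $(1-\eps)|B|$.
\end{lemma}

\begin{proof}
Rotate so that the given frame is $\Z^3$, and rescale $B$ to the unit ball. The
bound of Lemma \ref{lem:cons} becomes $C(T)m(B)$.

Choose $\kappa$ small in terms of $\eps$ and $c_0$, and take $\sigma<1$ from
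Lemma \ref{lem:dc}. Choose an integer $j$ so large that $3^{-j}$ and $1/j$ are
small compared with $\sigma$. Then choose $w$ small compared with $\sigma$, and
so small that every frame has at most one representation
\begin{equation}\label{eq:rep}
 \rho v,\qquad\|\rho-I\|<w,\quad v\in\cT,\quad
 \operatorname{depth}v\le j^2+j+1 .
\end{equation}
Put $\beta=\min(w/5,\eps/2)$. The number $\eta$ is chosen last.

\emph{A band of small volume.} For $k=j,2j,\dots,j^2$ consider the set of points
$y\in2B$ at which $f(y)$ has the form (\ref{eq:rep}) with
$k<\operatorname{depth}v\le k+j$. These $j$ sets are disjoint. Fix $k$ for which
the volume is at most $|2B|/j$. When $f(y)$ has the form (\ref{eq:rep}) with
$\operatorname{depth}v\le k$, write $f(y)=\rho(y)v(y)$.

Let $\psi:SO(3)\to[0,1]$ be continuous with support in $\|\rho-I\|<w$, and let
$H\subset\cT$. Define $u_{\psi,H}(y)=\psi(\rho(y))$ if $v(y)$ is defined and lies
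in $H$, and $u_{\psi,H}(y)=0$ otherwise.

\emph{Claim.} Suppose that $H=\cT$ and $n$ is any unit vector, or that $H$ is a
branch cut off by an edge with diagonal $n$. Then $u_{\psi,H}$ is
$(\sigma,n)$-layered if $\eta$ is small enough.

Let $\tau\perp n$ be a unit vector. Define $V:\cT\to\R^3$ as follows. Up to depth
$k$ put $V=\tau1_H$. For a vertex $v$ with $k<\operatorname{depth}v\le k+j$,
joined to its parent $v^-$ along the diagonal $\nu$, put
$V(v)=(V(v^-)\cdot\nu)\nu$. At greater depths put $V=0$. On every edge up to
depth $k+j$, the values of $V$ at the two ends have the same component along the
diagonal of the edge. Consecutive diagonals have inner product $\pm1/3$, so
$|V|\le3^{1-i}$ at depth $k+i$. On the edges from depth $k+j$ to depth $k+j+1$
the components therefore differ by at most $3^{-j}$.

Put $T_0(\rho v)=\psi(\rho)\,\rho V(v)$ on the frames (\ref{eq:rep}), and $T_0=0$
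on all other frames. The twins of $\rho v$ are the frames $\rho v'$ with $v'$
adjacent to $v$. So $T_0$ is a continuous field with imbalance at most $3^{-j}$.
Theorem \ref{thm:bal} gives a smooth balanced field $T$ within $C3^{-j}$ of it.
Outside the band we have $|T_0(f)-u_{\psi,H}\tau|\le w$. The function $Z$ of
Lemma \ref{lem:cons} thus satisfies $|Z|\le2$ and
$$
 \int_{2B}\big(|Z-u_{\psi,H}\tau|+|\dv Z|\big)
 \le C\big(3^{-j}+w+1/j\big)+C(T)\eta\le\sigma .
$$
This proves the claim. Below it is used for a finite list of data $k,\psi,H,\tau$
that depends only on $\eps$ and $c_0$. So one value of $\eta$ serves for all of
them.

\emph{The rotation $\rho(y)$ is nearly constant.} Let $\psi_0$ be equal to $1$
for $\|\rho-I\|\le\beta$ and to $0$ for $\|\rho-I\|\ge2\beta$. Apply Lemma
\ref{lem:dc} with $u=u'=u_{\psi_0,\cT}$ and with the directions $n_1,n_2$. It
shows that the variance of $u$ on $Q(n_1,n_2)$ is at most $\kappa$. By
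hypothesis $u=1$ on a set of volume at least $c_0|B|$. Therefore
\begin{equation}\label{eq:full}
 \int_B(1-u_{\psi_0,\cT})\le C\sqrt{\kappa/c_0}.
\end{equation}
Cover the set $\|\rho-I\|\le2\beta$ by a fixed family of at most $C$ balls of
radius $\beta/2$. By (\ref{eq:full}) one of them, with center $\rho_*$, contains
$\rho(y)$ on a subset of $B$ of volume at least $c|B|$. Repeat the argument with
a function $\psi$ that equals $1$ on this ball and vanishes at distance $\beta$
or more from $\rho_*$. We find that $\rho(y)$ is defined and
$\|\rho(y)-\rho_*\|\le\beta$ on all of $B$ except for a set of volume
$C\sqrt\kappa$.

\emph{The vertex $v(y)$ stays on one edge.} Let $\mu(H)=\int_Bu_{\psi_0,H}$. This
is a finitely supported measure on $\cT$, and its total mass is close to $|B|$ by
(\ref{eq:full}). If $H,H'$ are distinct branches at one vertex, then
$u_{\psi_0,H}u_{\psi_0,H'}=0$, and Lemma \ref{lem:dc} gives
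$\mu(H)\mu(H')\le C\kappa$. So at every vertex at most one branch has mass
greater than $C\sqrt\kappa$.

Choose a vertex $F$ at which every branch carries at most half of the mass. Let
$F'$ be its neighbor in the heaviest branch. The other three branches at $F$ have
mass at most $C\sqrt\kappa$. The branch at $F'$ that contains $F$ carries at
least half of the mass, so the other three branches at $F'$ also have mass at
most $C\sqrt\kappa$. Together with (\ref{eq:full}) this shows that
$v(y)\in\{F,F'\}$ outside a subset of $B$ of volume $C\sqrt{\kappa/c_0}$. The
twin frames $\rho_*F$ and $\rho_*F'$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orient}]
We may assume that $\eps<1/2$. Let $L=2000$ and $c_0=1/(32L^3)$. Take $\beta$ and
$\eta$ from Lemma \ref{lem:spread}, and decrease $\eta$ so that it is small
compared with $\beta$. We show by induction on $\lfloor\log_Lr\rfloor$ that the
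conclusion of the lemma holds for every ball of radius $r\ge1$ with
$m(B)\le\eta$. It is enough to verify its hypothesis.

Let $r<L$. There is a point $y\in\frac12B$ with $e(y)\le2\eta$. By (A), $f$ is
within $\beta$ of one frame on at least a quarter of $B(y,1/2)$. This set lies in
$B$ and has volume at least $c_0|B|$.

Let $r\ge L$, and let $B'$ be a ball of radius $r/L$ whose center is uniformly
distributed in $\frac12B$. Then $6B'\subset6B$, and a given point belongs to
$6B'$ with probability at most $(12/L)^3$. So the mean of $m(B')$ is at most
$12^3L^{-1}m(B)\le\eta$. Choose $B'$ with $m(B')\le\eta$. By the induction
hypothesis, $f$ is within $\beta$ of one frame on at least a quarter of $B'$.
Again this set lies in $B$ and has volume at least $c_0|B|$.
\end{proof}

\section{Order of positions}\label{sect:pos}

In this section we prove Theorem \ref{thm:pos}. Place the center of $B$ at the
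origin, and let $Q_i$ be the cube of half-side $100^i\lceil r\rceil$ about it,
$0\le i\le3$.

\subsection{Development along good planes}
For $z\in\Z^3\cap Q_3$ let $e_z$ be the integral of $e$ over the unit cube
centered at $z$. Call a plane $x_i=k$, $k\in\Z$, \emph{good} if it meets $Q_3$
and the sum of $e_z$ over its points is at most $\sqrt\eta$. In each direction at
most $\sqrt\eta\,r$ planes meeting $Q_3$ fail to be good. In particular, some
good plane of each direction meets $Q_0$.

Let $U$ be the part of $Q_3$ covered by the good planes. It is a complex of unit
squares. It is homotopy equivalent to a cube with finitely many interior points
removed, so it is simply connected. For every vertex $z$ of $U$ there is a Barlow
packing $P_z$ to which $X$ is $e_z$-close on $B(z,19)$.

For adjacent vertices $z,z'$ apply (B), with $s=0$, to $P_z$ and $P_{z'}$. We get
an isometry $h_{zz'}$ that moves $B(z,12)$ by at most $C(e_z+e_{z'})$ and
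satisfies $h_{zz'}P_{z'}=P_z$ on this ball. The product of these isometries
around a square, or along an edge and back, is close to the identity and
preserves $P_z$ near $z$. So it is the identity. Hence there are isometries $g_z$
with $g_{z'}=g_zh_{zz'}$ for all adjacent vertices.

Let $A_z$ be the linear part of $g_z$, and let $u(z)=g_z(z)$. Then
\begin{equation}\label{eq:dev}
 \|A_{z'}-A_z\|+|u(z')-u(z)-A_z(z'-z)|\le C(e_z+e_{z'}).
\end{equation}

\begin{lemma}\label{lem:dev}
There is an isometry $\gamma$ such that for every vertex $z$ of $U$ the map
$\gamma^{-1}g_z$ moves the points of $B(z,19)$ by at most $C\sqrt\eta$.
\end{lemma}

\begin{proof}
Consider one good plane. In each of its two coordinate directions choose a grid
line on which $\sum e_z\le\sqrt\eta/r$, and let $z_0$ be the common point of
these lines. By (\ref{eq:dev}), $A_z$ varies by at most $C\sqrt\eta/r$ on them,
and so $|u(z)-g_{z_0}(z)|\le C\sqrt\eta$ on them. Again by (\ref{eq:dev}), the
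absolute values of the mixed second differences of $u$ in the plane have sum at
most $C\sqrt\eta$. Summing these differences over rectangles with corner $z_0$,
we get $|u(z)-g_{z_0}(z)|\le C\sqrt\eta$ in the whole plane. We also have
$\|A_z-A_{z_0}\|\le C\sqrt\eta$ there. So the lemma holds on each good plane with
an isometry that depends on the plane.

Take three mutually perpendicular good planes. Their isometries have the same
orientation, and each two of them agree up to $C\sqrt\eta$ on the common segment
of their planes. This determines the images of the three coordinate vectors up to
$C\sqrt\eta/r$. Each two of these images come from one isometry, so they are
orthonormal up to $C\sqrt\eta/r$. It follows that the three linear parts agree up
to $C\sqrt\eta/r$, and the three isometries agree up to $C\sqrt\eta$ on $Q_3$.
Any two good planes are linked by at most two such triples.
\end{proof}

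Replace $P_z$ by $\gamma^{-1}g_zP_z$. Now $P_z$ is $C\sqrt\eta$-close to $X$ on
$B(z,18)$, and for adjacent vertices $P_z$ and $P_{z'}$ \emph{coincide} on
$B(z,11)$. So every $y\in U$ has a well-defined \emph{local model}
$P_z\cap B(y,5)$, where $z$ is a corner of a square containing $y$. It remains
to show that the local models over $Q_0$ come from one Barlow packing.

\subsection{Twin planes are parallel}

\begin{lemma}\label{lem:conn}
Let $\Pi$ be a plane and $i\le2$. Any two points of $\Pi\cap U\cap Q_i$ are
joined by a path in $\Pi\cap U\cap Q_{i+1}$.
\end{lemma}

\begin{proof}
After a permutation of the coordinates, $\Pi$ is a graph over $(x_1,x_2)$ with
slopes at most $1$ in absolute value. Fix good planes $x_1=k_1$ and $x_2=k_2$
that meet $Q_0$. They cut $\Pi$ in two intersecting lines. A given point of
$\Pi\cap U\cap Q_i$ lies on a line contained in $\Pi$ and in a good plane. This
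line reaches one of the two fixed lines, and then their common point can be
reached, without leaving $Q_{i+1}$.
\end{proof}

Say that $\Pi$ is a \emph{twin plane at} $y\in U$ if $y\in\Pi$ and $\Pi$ is a
twin plane of the local model at $y$. This property is preserved along paths in
$\Pi\cap U$.

Suppose that $\Pi,\Pi'$ are twin planes at two points of $U\cap Q_1$, and that
their unit normals have inner product $\pm1/3$. The line $\Pi\cap\Pi'$ then meets
$10Q_1$. Its unit direction has a coordinate of absolute value at least
$1/\sqrt3$, so it meets a good plane at a point $y\in Q_2$. By Lemma
\ref{lem:conn}, both $\Pi$ and $\Pi'$ are twin planes at $y$. This is impossible,
since the twin planes of a Barlow packing are parallel.

Now follow a polygonal path in the connected set $U\cap Q_1$. Between two
consecutive twin planes met by the path, the frame of the local model is
constant. The normals of both planes are diagonals of this frame, so by the
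previous paragraph they are parallel. Thus all twin planes at points of
$U\cap Q_1$ have a common normal $n$. If there are none, then the tiles at all
points of $U\cap Q_1$ belong to one fcc packing $P$.

Otherwise call $n\cdot y$ the height of $y$. By Lemma \ref{lem:conn}, two points
of $U\cap Q_0$ at the same height are joined in $U\cap Q_1$ by a path of constant
height. This path either lies in a twin plane or meets none. In both cases the
fcc packings to which the tiles belong do not change along it. So the fcc packing
of the tile at $y\in U\cap Q_0$ depends only on the height. The heights form an
interval. On this interval the fcc packing is locally constant, except at the
twin planes, where it is replaced by its mirror image. These pieces extend to a
Barlow packing $P$.

In both cases, for every vertex $z\in U\cap Q_0$ a tile of $P_z$ that contains
$z$ is a tile of $P$. Let $x\in B$ be a point of $X$ or of $P$ whose nearest
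integer point $z$ lies in $U$. Since $|x-z|\le\sqrt3/2<2/\sqrt3$, this common
tile has a vertex within $C\sqrt\eta$ of $x$. The vertex belongs to $P$ and is
within $C\sqrt\eta$ of $X$. At most $(\sqrt\eta\,r)^3$ integer points of $Q_0$
lie outside $U$, so at most $C\eta^{3/2}r^3$ points $x$ are left out. This proves
Theorem \ref{thm:pos}. \qed

\section{Examples}\label{sect:ex}

The following two packings prove part (c) of Theorem \ref{thm:main}. In both of
them $\ell$ is a large multiple of $4$.

\subsection{Grain boundaries}
Let $\rho$ be the rotation by $10^\circ$ about a coordinate axis. Divide space
into cubes of side $\ell$, fill them alternately with $D_3$ and $\rho D_3$, and
delete the points within distance $1$ of the faces. The deficit is at most
$C/\ell$. In a ball of radius at least $C\ell$, each of the frames $\Z^3$ and
$\rho\Z^3$ occupies more than a third of the volume. These frames are neither
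equal nor twins, so the ball is not $\eps_0$-oriented for small $\eps_0$. Take
$\ell$ of order $\delta^{-1}$.

\subsection{Crossing stacking faults}
Let $b_1=(1,1,-2)/3$ and $b_2=(1,-1,2)/3$, so that $b_i\perp N_i$. Divide space
into the prisms
$$
 \lfloor N_1\cdot y/\ell\rfloor=i,\qquad\lfloor N_2\cdot y/\ell\rfloor=j
 \qquad(i,j\in\Z),
$$
and fill the prism $(i,j)$ with $D_3+ib_1+jb_2$. Across a wall with normal $N_1$,
the vector $(1,1,0)$ between consecutive layers is replaced by $(1,1,0)+b_1$.
Modulo the lattice of a layer this is $(1,1,4)/3$, which has length $\sqrt2$ and
leads to the other set of holes. So near the wall we have a Barlow packing, and
the same is true for the walls with normal $N_2$. After deleting the points
within distance $10$ of the edges of the prisms we obtain a packing $X$ with
deficit at most $C/\ell^2$.

Let $v=(\ell/2,0,0)\in D_3$. Let $x\in X$ be such that the fractional parts of
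$N_1\cdot x/\ell$ and $N_2\cdot x/\ell$ both lie in $(0.6,0.9)$. Then
$$
 x-v,\qquad x,\qquad x+v+b_1+b_2
$$
are points of $X$, and their second difference is $b_1+b_2=(2/3,0,0)$. The second
difference of three points of a Barlow packing is zero or has length at least
$\sqrt{2/3}$. So the three points cannot all be within $0.03$ of one Barlow
packing. A ball of radius $r\ge C\ell$ contains at least $cr^3$ such triples, and
a point belongs to at most three of them. Hence the ball is not
$\eps_0$-stacked for small $\eps_0$. Take $\ell$ of order $\delta^{-1/2}$.

\section{Applications}

\subsection{Packings in a container}
Optimal packings in a large smooth convex container need not be subsets of a
lattice packing \cite{sch06}. They are nevertheless made of grains comparable in
size with the container.

\begin{corollary}\label{cor:box}
Let $K$ be a convex body, $A\ge0$ and $\eps>0$. There are $c,M>0$, depending on
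$K,A,\eps$, such that the following holds for large $L$. Let $X\subset LK$ be a
packing with $|X|\ge|LK|/2-AL^2$. Then for all centers $z\in LK$ outside a set of
volume $\eps|LK|$, the ball $B(z,cL)$ is $\eps$-oriented and the ball
$B(z,c\sqrt L)$ is $\eps$-stacked. Moreover, there are $M$ frames such that $f$
is within $\eps$ of one of them outside a subset of $LK$ of volume $\eps|LK|$.
\end{corollary}

Averaging over the translates of $D_3$ shows that every largest packing in $LK$
satisfies the hypothesis with $A=0$.

\begin{proof}
By Theorem \ref{thm:dis}, the mean of $e$ over $LK$ is at most $C(K,A)/L$. The
centers within distance $\lambda cL$ of the boundary form a fraction $O(c)$ of
$LK$. For the other centers, Markov's inequality and Theorems \ref{thm:orient}
and \ref{thm:pos} give the first assertion. For the second, apply the first with
$\eps/C$ in place of $\eps$, and take a maximal $cL$-separated set of
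non-exceptional centers. The corresponding balls are bounded in number, overlap
boundedly, and cover all the non-exceptional centers.
\end{proof}

\subsection{Spherical codes}
Let $\mathcal C\subset S^3$ be a largest code with angular separation $\theta$.
We pass from $\mathcal C$ to packings in a ball by two standard devices:
averaging over caps, and stretching a cap along its meridians (see, e.g.,
\cite[Section 6]{bm07}). For $o\in S^3$, map the cap of radius $\theta^{1/3}$
about $o$ to the tangent space by normal coordinates, and dilate by
$\sqrt2/\theta$. Normal coordinates do not decrease distances. So the code points
in the cap become a packing $X_o$ in a ball $K$ of radius
$R=\sqrt2\,\theta^{-2/3}$.

\begin{corollary}
For every $\eps>0$ there is $c>0$ such that the following holds for small
$\theta$. For all but a fraction $\eps$ of the points $o\in S^3$, all but a
fraction $\eps$ of the balls of radius $cR$ centered in $K$ are $\eps$-oriented
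for $X_o$. Thus $\mathcal C$ consists of grains of angular size at least
$c\theta^{1/3}$.
\end{corollary}

\begin{proof}
Cut $S^3$ into pieces of diameter of order $\theta^{1/3}$ by projecting the
subdivided boundary of a $4$-cube. In normal coordinates, fill each piece with a
random translate of the fcc lattice of minimum distance
$\theta(1+C\theta^{2/3})$, and delete the points within $\theta$ of the cuts.
This shows that $|\mathcal C|\ge2\sqrt2\,\pi^2\theta^{-3}(1-C\theta^{2/3})$.
Hence the mean of $|K|-2|X_o|$ over $o$ is at most $C\theta^{2/3}R^3\le CR^2$.
By Theorem \ref{thm:dis} this quantity is always at least $-CR^2$. So it is at
most $CR^2/\eps$ outside a fraction $\eps$ of the points $o$, and Corollary
\ref{cor:box} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bm07}
A.~Barg and O.~R. Musin, \emph{Codes in spherical caps}, Adv. Math. Commun.
\textbf{1} (2007), 131--149.

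\bibitem{bg17}
K.~J. B\"or\"oczky and A.~Glazyrin, \emph{Stability of optimal spherical codes},
arXiv:1711.06012.

\bibitem{brr24}
K.~J. B\"or\"oczky, D.~Radchenko, and J.~P.~G. Ramos, \emph{A quantitative
stability result for the sphere packing problem in dimensions 8 and 24}, J. Reine
Angew. Math. \textbf{808} (2024).

\bibitem{bg08}
J.~Bourgain and A.~Gamburd, \emph{On the spectral gap for finitely-generated
subgroups of $SU(2)$}, Invent. Math. \textbf{171} (2008), 83--121.

\bibitem{dnp19}
L.~De~Luca, M.~Novaga, and M.~Ponsiglione, \emph{$\Gamma$-convergence of the
Heitmann--Radin sticky disc energy to the crystalline perimeter}, J. Nonlinear
Sci. \textbf{29} (2019), 1273--1299.

\bibitem{dkmo01}
A.~DeSimone, R.~V. Kohn, S.~M\"uller, and F.~Otto, \emph{A compactness result in
the gradient theory of phase transitions}, Proc. Roy. Soc. Edinburgh Sect. A
\textbf{131} (2001), 833--844.

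\bibitem{eva90}
L.~C. Evans, \emph{Weak convergence methods for nonlinear partial differential
equations}, CBMS Regional Conference Series in Mathematics 74, Amer. Math. Soc.,
1990.

\bibitem{ft15}
L.~C. Flatley and F.~Theil, \emph{Face-centered cubic crystallization of
atomistic configurations}, Arch. Ration. Mech. Anal. \textbf{218} (2015),
363--416.

\bibitem{fks21}
M.~Friedrich, L.~Kreutz, and B.~Schmidt, \emph{Emergence of rigid polycrystals
from atomistic systems with Heitmann--Radin sticky disk energy}, Arch. Ration.
Mech. Anal. \textbf{240} (2021), 627--698.

\bibitem{gmp22}
\L.~Grabowski, A.~M\'ath\'e, and O.~Pikhurko, \emph{Measurable
equidecompositions for group actions with an expansion property}, J. Eur. Math.
Soc. \textbf{24} (2022), 4277--4326.

\bibitem{hal05}
T.~C. Hales, \emph{A proof of the Kepler conjecture}, Ann. of Math. (2)
\textbf{162} (2005), 1065--1185.

\bibitem{hal12}
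T.~C. Hales, \emph{Dense sphere packings: a blueprint for formal proofs},
Cambridge University Press, 2012.

\bibitem{lag02}
J.~C. Lagarias, \emph{Bounds for local density of sphere packings and the Kepler
conjecture}, Discrete Comput. Geom. \textbf{27} (2002), 165--193.

\bibitem{mas72}
J.~H. Mason, \emph{Can regular tetrahedra be glued together face to face to form
a ring?}, Math. Gaz. \textbf{56} (1972), 194--197.

\bibitem{sch06}
A.~Sch\"urmann, \emph{On packing spheres into containers}, Doc. Math.
\textbf{11} (2006), 393--406.

\bibitem{swi59}
S.~\'Swierczkowski, \emph{On chains of regular tetrahedra}, Colloq. Math.
\textbf{7} (1959), 9--10.

\end{thebibliography}
\end{document}
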